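\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newcommand{\R}{{\mathbb R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Supercritical absorption]{A Monotonicity Formula and a Regularity Theorem for Higher Order Problems with Supercritical Absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the sign condition $u\cdot g(u)\ge0$, with no growth restriction, makes the Dirichlet problem for
$$(-\Delta)^mu+g(u)=f\ \ \mbox{in}\ \Omega\subset\R^n,\qquad n>2m,$$
classically solvable. We show that it does if $m=2$, if $m=3$ and $n\le30$, or if $n\le 2m+4$, with an $L^\infty$ bound independent of $g$. For each $m\ge3$ it does not in high dimensions, even for the scalar nonlinearity $u^3$. The bound $30$ is optimal for gradient systems, and the bound $2m+4$ is optimal when $m$ is large. For systems with $g(u)=|u|^{p-1}u$ we find the exact range of supercritical $p$ in which interior regularity and the Liouville theorem hold. The maximum principle is replaced by a monotonicity formula of the kind found by D\'avila, Dupaigne, Wang and Wei.
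\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the semilinear equation
\begin{equation}\label{eq}
(-\Delta)^mu+g(u)=f\quad\mbox{in }\Omega\subset\R^n,
\end{equation}
where $m\ge2$, $n>2m$, and $u$ takes values in $\R^d$, $d\geq1$. Our only hypothesis on the nonlinearity is
\begin{equation}\label{sign}
g=\nabla G,\quad G\in C^1(\R^d),\quad G(0)=0,\quad y\cdot g(y)\ge0\ \mbox{ for all }y\in\R^d.
\end{equation}
When $d=1$ this says that $g$ is continuous and $tg(t)\ge0$. For second order equations, \eqref{sign} and the maximum principle give classical solutions however fast $g$ grows. Whether this remains true for higher order equations is a question that goes back to the 1970s.

D\'avila, Dupaigne, Wang and Wei \cite{DDWW} discovered a monotonicity formula for $\Delta^2u=|u|^{p-1}u$, and used it to reduce Liouville and regularity theorems to the study of homogeneous solutions. We bring their idea to \eqref{eq}. The answer to the question is yes for $m=2$ in all dimensions, and no for every $m\geq3$ in high dimensions. For systems, regularity is lost where the monotonicity formula is lost.

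\medskip

We begin with the formula. Put $N=n-2m$. In the variable $s=-\log|x|$, the operator $|x|^{2m}(-\Delta)^m$ has coefficients independent of $s$. On radial functions it acts as $P_0(\partial_s)$, where
$$P_0(z)=\prod_{j=0}^{m-1}(2j+z)(2j+N-z).$$
For $0\le a\le N/2$ and $\xi>0$, the argument of $P_0(a+i\xi)$ is
\begin{equation}\label{theta}
\theta_a(\xi)=\sum_{j=0}^{m-1}\int_{2j+a}^{2j+N-a}\frac{\xi\,dt}{t^2+\xi^2}.
\qquad\mbox{We set}\quad \Theta(a)=\sup_{\xi>0}\theta_a(\xi).
\end{equation}
The position of $\Theta$ relative to $\pi$ governs all our results. By Lemma \ref{lem range} below, there is an absolute constant $m_0$ such that
\begin{equation}\label{good}
\Theta(0)<\pi\quad\mbox{if}\quad
\begin{cases}m=2,\ \mbox{or}\\ m=3\mbox{ and }n\le30,\ \mbox{or}\\ n\le2m+4,\end{cases}
\end{equation}
\begin{equation}\label{bad}
\Theta(0)>\pi\quad\mbox{if}\quad
\begin{cases}m=3\mbox{ and }n\ge31,\ \mbox{or}\\ m\ge3\mbox{ and $n$ is large depending on $m$},\ \mbox{or}\\ m\ge m_0\mbox{ and }n\ge2m+5.\end{cases}
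\end{equation}

\begin{thm}\label{thm mono}
Assume $\Theta(0)<\pi$. There are constants $K,c_0>0$ and a quadratic form $\mathcal B(v)$ in the traces of $v,\partial_rv,\dots,\partial_r^{2m-1}v$ on the unit sphere, depending only on $m$ and $n$, with the following property. If $u$ is a smooth solution of $(-\Delta)^mu+g(u)=0$ in $B_R(x)$, then
$$E(r;x,u):=\mathcal B\big(u(x+r\,\cdot)\big)+Kr^{2m}\fint_{\partial B_r(x)}G(u)$$
satisfies, for $0<r<R$,
$$\frac{d}{dr}E(r;x,u)\ge r^{2m-1}\fint_{\partial B_r(x)}\big(u\cdot g(u)+2mKG(u)\big)\ge0.$$
Moreover $E(r;x,u)\to c_0|u(x)|^2$ as $r\to0$.
\end{thm}

\begin{rmk}
Thus $E$ plays the part of the spherical mean of $|u|^2$ in the second order theory. For $m=2$, the terms of $E$ that carry the factor $K$ come from the formula of \cite{DDWW} at homogeneity zero; compare also the formula of Chang, Wang and Yang \cite{CWY}. Higher order formulas for the Lane--Emden equation, under restrictions on the dimension or the exponent, are due to Blatt \cite{Bl} and to Luo, Wei and Zou \cite{LWZ1,LWZ2}. The dimension $30$ already occurs in \cite{LWZ1}.
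\end{rmk}

Next consider the model equation
\begin{equation}\label{power}
(-\Delta)^mu+|u|^{p-1}u=0,\qquad p>p_S:=\frac{n+2m}{n-2m}.
\end{equation}
By an \emph{energy solution} we mean a distributional solution in $H^m_{loc}\cap L^{p+1}_{loc}$. The equation is invariant under $u\mapsto\lambda^au(\lambda\,\cdot)$, where $a=\frac{2m}{p-1}\in(0,N/2)$. The function $\Theta$ is continuous and strictly decreasing on $(0,N/2]$, vanishes at $N/2$, and tends to $\Theta(0)$ at $0$. We may therefore define
$$p_c(m,n)=\begin{cases}+\infty&\mbox{if }\Theta(0)\le\pi,\\ 1+2m/a_c,\ \mbox{ where }\Theta(a_c)=\pi,&\mbox{if }\Theta(0)>\pi.\end{cases}$$
Then $p<p_c$ if and only if $\Theta(a)<\pi$.

\begin{thm}\label{thm liouville}
Let $p>p_S$.
\begin{itemize}
\item If $p<p_c(m,n)$, every energy solution of \eqref{power} in an open set $\Omega$ satisfies
$$|u(x)|\le C\operatorname{dist}(x,\partial\Omega)^{-\frac{2m}{p-1}}\quad\mbox{a.e. in }\Omega,$$
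with $C=C(m,n,p,d)$. In particular $u\equiv0$ if $\Omega=\R^n$.
\item If $p\ge p_c(m,n)$ and $d\ge2$, then \eqref{power} has an energy solution in $\R^n$ that is unbounded near the origin.
\end{itemize}
\end{thm}

We now let $\Omega$ be a smooth bounded domain and impose Dirichlet conditions:
\begin{equation}\label{dir}
(-\Delta)^mu+g(u)=f\ \mbox{ in }\Omega,\qquad u\in H^m_0(\Omega;\R^d).
\end{equation}
The associated energy is
$$J(u)=\int_\Omega\frac12|\nabla^mu|^2+G(u)-f\cdot u .$$
The following is our main result.

\begin{thm}\label{thm main}
Let $\Omega$ be a smooth bounded domain.
\begin{itemize}
\item Assume $\Theta(0)<\pi$. Let $g$ satisfy \eqref{sign}, and let $f\in L^q(\Omega)$ with $q>\frac n{2m}$ and $2\le q<\infty$. Then $J$ has a minimizer in $H^m_0(\Omega;\R^d)$. Every minimizer, and every bounded weak solution of \eqref{dir}, satisfies
\begin{equation}\label{apriori}
\|u\|_{L^\infty(\Omega)}\le C\|f\|_{L^q(\Omega)},
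\end{equation}
where $C=C(m,n,d,q,\Omega)$ does not depend on $g$. Consequently \eqref{dir} has a solution in $W^{2m,q}(\Omega)$. It is in $C^{2m}(\overline\Omega)$ if $f$ is H\"older continuous and $g$ is locally H\"older continuous.
\item Assume $\Theta(0)>\pi$ and $d\ge2$. For every large odd integer $p$ there is $f\in C_0^\infty(\Omega)$ such that \eqref{dir}, with $g(u)=|u|^{p-1}u$, has no bounded solution.
\end{itemize}
\end{thm}

The negative results are not peculiar to systems.

\begin{thm}\label{thm real}
Let $d=1$, and assume one of the following:
\begin{itemize}
\item $m\ge3$, $p>1$, and $n$ is large depending on $m$ and $p$;
\item $m\ge m_0$, $n\ge2m+5$, and $p\ge8m+1$.
\end{itemize}
Then \eqref{power} has a real radial energy solution in $\R^n$ that is unbounded near the origin. If $p$ is an odd integer, then for every smooth bounded $\Omega$ there is $f\in C_0^\infty(\Omega)$ such that \eqref{dir}, with $g(u)=u^p$, has no bounded solution.
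\end{thm}

\begin{rmk}
For scalar equations, then, $2m=4$ is the highest order at which the sign condition suffices in all dimensions, and $N=4$ is the largest value of $n-2m$ for which it suffices at all orders. Two points are not decided here. The first part of Theorem \ref{thm main} is not proved when $\Theta(0)=\pi$. This can happen for at most one $n$ for each $m$, and does not happen if $m\le3$ or $m\ge m_0$. Also, for $3\le m<m_0$ we do not determine the first dimension in which a real-valued counterexample exists.
\end{rmk}

Let us compare these statements with earlier work. Weak solutions of scalar problems such as \eqref{dir} exist under the sign condition alone; see Brezis and Browder \cite{BB}. Classical solutions were obtained by von Wahl \cite{vW} and Luckhaus \cite{Lu} when $g$ grows at most like $|u|^{p_S}$. Grunau and Sweers \cite{GS} used local maximum principles to allow faster growth on one half-line, at the price of slower growth on the other. For fourth order equations, Tomi \cite{To} avoided growth conditions by applying the maximum principle to an auxiliary function, which requires monotonicity assumptions on $g$. For \eqref{power} in $\R^n$ with no condition at infinity, Bernis \cite{Be} treated subcritical exponents.

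A different route is Maz'ya's weighted positivity: one tests the equation with $|x-x_0|^{2m-n}u$. This works in arbitrary domains, but the resulting form is positive only for $n\le7$ if $m=2$, and for $n\le2m+2$ if $m\ge3$; see \cite{Ma}. Li \cite{Li} has recently shown that solutions of the linear problem in arbitrary domains can be unbounded if $m=2$, $n\ge9$, or if $m\ge3$, $n\ge2m+3$. To our knowledge, classical solvability under \eqref{sign} alone was open beyond Maz'ya's dimensions, even for $m=2$, and no counterexample was known for any $m$.

We close with an outline of the proofs. As in \cite{DDWW}, we read the equation as an evolution in the scaling parameter and multiply it by the generator of the scaling. This controls the deviation of $u$ from homogeneity, provided $\Theta<\pi$. Multiplying by $u$ itself controls homogeneous functions. We do not pass to a blow-up limit, since a general $g$ has no scaling. Instead we add a large multiple of the first identity to the second, and obtain a single coercive inequality (Section \ref{sec mono}). The same combination of multipliers underlies Popov's criterion in control theory \cite{Po}. When $\Theta$ reaches $\pi$, there are solutions that spiral or oscillate in $\log|x|$, so that their blow-ups are not homogeneous (Section \ref{sec homog}). Section \ref{sec liouville} proves the positive part of Theorem \ref{thm liouville}, and Section \ref{sec dir} that of Theorem \ref{thm main}.

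\section{Proof of the monotonicity formula}\label{sec mono}

Write $x=e^{-s}\omega$ with $|\omega|=1$, so that $\partial_s=-x\cdot\nabla$. Let $v_\ell(s)$ be the projection of $v(s,\cdot)$ on the spherical harmonics of degree $\ell$. For such a harmonic $Y$,
$$-\Delta(|x|^{-z}Y)=(\ell+z)(\ell+n-2-z)|x|^{-z-2}Y.$$
Iterating, we find
\begin{equation}\label{symbol}
\big(|x|^{2m}(-\Delta)^mv\big)_\ell=P_\ell(\partial_s)v_\ell,\qquad
P_\ell(z)=\prod_{j=0}^{m-1}(\ell+2j+z)(\ell+2j+N-z).
\end{equation}

\begin{lem}\label{lem range}
Statements \eqref{good} and \eqref{bad} hold.
\end{lem}

\begin{proof}
The function $\theta_0$ is continuous and positive. It tends to $\pi/2$ as $\xi\to0$ and to $0$ as $\xi\to\infty$. It is strictly increasing in $N$.

If $m=2$ or $N\le4$, almost every $t>0$ lies in at most two of the intervals $[2j,2j+N]$, and large $t$ lie in none. Since $\int_0^\infty\xi(t^2+\xi^2)^{-1}dt=\pi/2$, we get $\theta_0<\pi$, and hence $\Theta(0)<\pi$.

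If $m=3$, then $0<\theta_0<3\pi/2$, so $\pi-\theta_0(\xi)$ has the sign of $\im P_0(i\xi)$. With $y=\xi^2+iN\xi$ we have $P_0(i\xi)=y(y+2N+4)(y+4N+16)$, and
$$\im P_0(i\xi)=N\xi\left[3\xi^4-(N^2-12N-40)\xi^2+8(N+2)(N+4)\right].$$
For $N=24$ the bracket is positive, because $248^2<96\cdot26\cdot28$. For $N=25$ it takes negative values, because $285^2>96\cdot27\cdot29$. Monotonicity in $N$ settles the case $m=3$.

For fixed $m$ and $a$,
\begin{equation}\label{largen}
\theta_a(\sqrt n)\to m\pi/2\quad\mbox{as }n\to\infty.
\end{equation}
Finally, if $N\ge5$ and $0\le a\le1/4$, then
\begin{equation}\label{largem}
\theta_a(\sqrt m)\ge\frac92\sum_{j=0}^{m-1}\frac{\sqrt m}{(2j+5)^2+m}\ge\frac94\int_5^{2m+5}\frac{\sqrt m\,dt}{t^2+m},
\end{equation}
and the right-hand side tends to $9\pi/8$ as $m\to\infty$. These two facts give the rest of \eqref{bad}.
\end{proof}

Given $a$ and $K$, define
$$\sigma_b(\xi,\ell)=\re\left[\big(1+K(b-a)-iK\xi\big)P_\ell(b+i\xi)\right],\qquad \rho=\xi^2+\ell^2 .$$

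\begin{lem}\label{lem symbol}
Let $0\le a<N/2$ and $\Theta(a)<\pi$. There are $K,\delta,c>0$ such that
\begin{equation}\label{sigma}
\sigma_b(\xi,\ell)\ge c\left[b+\rho(1+\rho)^{m-1}\right]
\end{equation}
for all $\xi\in\R$, all integers $\ell\ge0$, and all $b\ge0$ with $|b-a|\le\delta$.
\end{lem}

\begin{proof}
By evenness and continuity we may assume $\xi>0$. The argument of $P_\ell(a+i\xi)$ is
$$\theta=\sum_{j=0}^{m-1}\int_{\ell+2j+a}^{\ell+2j+N-a}\frac{\xi\,dt}{t^2+\xi^2}.$$
Therefore
$$0<\theta\le\theta_a(\xi)\le\Theta(a)<\pi,\qquad \theta\le\frac{mN\xi}{\xi^2+(\ell+a)^2}.$$
Moreover
$$\sigma_a=|P_\ell(a+i\xi)|\,(\cos\theta+K\xi\sin\theta),\qquad \xi\sin\theta>0.$$
Fix $R$ large and $\xi_0$ small, independently of $K$, and distinguish three cases.

(1) Either $\rho\ge R^2$, or $\xi\le\xi_0$ and $\ell+a>0$. Then $\theta\le\pi/3$, so $\cos\theta\ge1/2$.

(2) $\rho\le R^2$ and $\xi\ge\xi_0$. By compactness $\xi\sin\theta$ has a positive lower bound, so $\cos\theta+K\xi\sin\theta\ge1$ for large $K$.

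(3) $\ell=a=0$ and $\xi\le\xi_0$. Then $\theta=\pi/2+O(\xi)$, so $\cos\theta+K\xi\sin\theta\ge\xi$ for large $K$.

In the first two cases $|P_\ell(a+i\xi)|\ge c(1+\rho)^m$, and in the third $|P_0(i\xi)|\ge c\xi$. Fixing $K$, we obtain \eqref{sigma} for $b=a$.

As a polynomial in $(\xi,\ell)$, $P_\ell(b+i\xi)$ has the real leading part $\rho^m$. Hence $\sigma_b$ has degree at most $2m$ in $(\xi,\ell)$. We can thus write $\sigma_b=\sigma_a+(b-a)\tau_b$, where $\tau_b$ is a polynomial in $(b,\xi,\ell)$ and $|\tau_b|\le C(1+\rho)^m$ for $|b-a|\le1$. If $a>0$, \eqref{sigma} follows for small $\delta$. If $a=0$, then $\tau_0(0,0)=P_0'(0)>0$, so $\tau_b\ge c$ when $b$ and $\rho$ are small. For $\rho$ bounded away from zero, $b\tau_b$ is absorbed by $\sigma_0$ if $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm mono}]
Take $x=0$, and apply Lemma \ref{lem symbol} with $a=b=0$. For each $\ell$, the polynomial $\sigma_0(\cdot,\ell)$ is even and nonnegative. So it equals $R_\ell(i\xi)R_\ell(-i\xi)$ for a real polynomial $R_\ell$ of degree at most $m$. The symmetric polynomial
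$$\tfrac12\left[(1+Kz')P_\ell(z)+(1+Kz)P_\ell(z')\right]-R_\ell(z)R_\ell(z')$$
vanishes when $z'=-z$. Hence it has the form $(z+z')\sum_{j,k<2m}\beta^\ell_{jk}z^jz'^k$. The coefficients of $R_\ell$, and so the $\beta^\ell_{jk}$, grow at most polynomially in $\ell$. Also $R_0(0)=0$, whence $\beta^0_{00}=P_0'(0)/2=:c_0>0$.

Using the normalized measure on the sphere, set
$$\mathcal B\big(u(e^{-s}\cdot)\big)=\sum_\ell\sum_{j,k}\beta^\ell_{jk}\fint\partial_s^ju_\ell\cdot\partial_s^ku_\ell .$$
The series converges with its derivatives, because $u$ is smooth. By construction,
$$\fint|x|^{2m}(-\Delta)^mu\cdot(u+Ku_s)=\frac{d\mathcal B}{ds}+\sum_\ell\fint|R_\ell(\partial_s)u_\ell|^2 .$$
By the equation, the left-hand side equals
$$-e^{-2ms}\fint\big(u\cdot g(u)+2mKG(u)\big)-K\frac d{ds}\Big(e^{-2ms}\fint G(u)\Big).$$
Since $d/ds=-r\,d/dr$, and $G\ge0$ by \eqref{sign}, this proves the differential inequality. As $r\to0$, $u(r\,\cdot)\to u(0)$ smoothly, so $E\to c_0|u(0)|^2$.
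\end{proof}

\begin{rmk}
For $m=2$ one has
$$\xi\im P_\ell(i\xi)=2(n-4)\,\xi^2\left[\xi^2+(n-2)+\ell(\ell+n-2)\right].$$
Up to the factor $n-4$, these are the three nonnegative terms in \cite[Section 2]{DDWW}, with $p=\infty$.
\end{rmk}

For the applications we need an integrated version of the formula, valid for functions with only $m$ derivatives. For a function $\varphi$ and a vector field $X$, put
\begin{align*}
D(u;\varphi)&=\int\nabla^mu:\nabla^m(\varphi u),\\
I(u;X)&=\int\nabla^mu:[\nabla^m,X\cdot\nabla]u-\frac12|\nabla^mu|^2\dv X .
\end{align*}
The commutator contains only derivatives of $u$ of orders $1,\dots,m$. If $u$ is smooth with compact support, then
$$D(u;\varphi)=\int(-\Delta)^mu\cdot\varphi u,\qquad I(u;X)=\int(-\Delta)^mu\cdot(X\cdot\nabla)u.$$
If $u\in H^m$ and $\Phi_t$ is the flow of $X\in C_0^\infty$, a change of variables gives
\begin{equation}\label{inner}
\frac d{dt}\Big|_{t=0}\frac12\int|\nabla^m(u\circ\Phi_t)|^2=I(u;X).
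\end{equation}
Suppose that $|\nabla^j\varphi|\le C|x|^{\beta-N-j}$ and $|\nabla^jX|\le C|x|^{\beta-N+1-j}$ for $j\le m$. Then the integrands of $D$ and $I$ are bounded by
\begin{equation}\label{dom}
C\sum_{k=0}^m|\nabla^ku|^2|x|^{2k+\beta-n},
\end{equation}
and for $I$ the term $k=0$ is not needed. For $b>0$ we use the notation
$$\varphi_b=|x|^{2b-N},\qquad X_b=|x|^{2b-N}x,\qquad \dv X_b=(2m+2b)\varphi_b,$$
$$\|u\|_b^2=b\int|u|^2|x|^{2b-n}+\sum_{k=1}^m\int|\nabla^ku|^2|x|^{2k+2b-n}.$$

\begin{prop}\label{prop}
Let $a,K,\delta$ be as in Lemma \ref{lem symbol}. There is $c>0$ such that
$$Q_b(u):=(1-Ka)D(u;\varphi_b)-KI(u;X_b)\ge c\|u\|_b^2$$
for all $b>0$ with $|b-a|\le\delta$ and all compactly supported $u\in H^m(\R^n;\R^d)$ with $\|u\|_b<\infty$.
\end{prop}

\begin{proof}
For fixed $b$, the form $Q_b$ is continuous in the norm $\|\cdot\|_b$ by \eqref{dom}. Cutting off near the origin and mollifying, we may assume $u\in C_0^\infty(\R^n\setminus\{0\})$. Write $u=e^{bs}w$, and let $\hat w_\ell$ be the unitary Fourier transform of $w_\ell$ in $s$. By \eqref{symbol} and Plancherel's theorem,
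\begin{align*}
Q_b(u)&=\iint e^{-2bs}\,|x|^{2m}(-\Delta)^mu\cdot\big((1-Ka)u+Ku_s\big)\,ds\,d\omega\\
&=\sum_\ell\int_\R\sigma_b(\xi,\ell)\,\|\hat w_\ell(\xi)\|^2_{L^2(\mathbb S^{n-1})}\,d\xi .
\end{align*}
For $k\ge1$ we have $|x|^k|\nabla^ku|\le C\sum_{1\le i+j\le k}|\partial_s^i\nabla_\omega^ju|$. Hence $\|u\|_b^2$ is bounded by the same sum of integrals with $\sigma_b$ replaced by
$$b+C(b^2+\rho)(1+b^2+\rho)^{m-1}.$$
This is at most $C\sigma_b$ by \eqref{sigma}.
\end{proof}

The multipliers $\varphi_b$ and $X_b$ are singular, and we justify their use as follows. Let $u\in H^m$ and $G(u)\in L^1$ have compact support. Call $x_0$ a \emph{good point} if it is a Lebesgue point of $|u|^2$ and
$$\int\sum_{k=1}^m|\nabla^ku|^2|x-x_0|^{2k-n}+G(u)|x-x_0|^{-N}\,dx<\infty .$$
By Fubini's theorem almost every point is good. Suppose the origin is good. Then $\|u\|_b<\infty$ for all $b>0$. Writing $|x|^{2b-n}=(n-2b)\int_{|x|}^\infty r^{2b-n-1}dr$, we also see that
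\begin{equation}\label{lebesgue}
\lim_{b\to0}\,b\int|u|^2|x|^{2b-n}=\tfrac12|\mathbb S^{n-1}|\,|u(0)|^2 .
\end{equation}
Let $\chi\geq0$ be smooth, zero near $0$ and equal to $1$ outside $B_1$. If $\varphi$ and $X$ obey the bounds above \eqref{dom} with $\beta=2b$, then so do $\chi(x/\varepsilon)\varphi$ and $\chi(x/\varepsilon)X$, uniformly in $\varepsilon$. By dominated convergence we may let $\varepsilon\to0$ in $D$, in $I$, and in $\int G(u)\dv X$. We shall do so without further comment.

\section{Homogeneous and oscillating solutions}\label{sec homog}

In this section $p>p_S$ and $a=\frac{2m}{p-1}$. Equation \eqref{power} has no nontrivial homogeneous energy solution $|x|^{-a}w(\omega)$. Indeed, testing the equation on the sphere with $w$ gives
$$\sum_\ell P_\ell(a)\int|w_\ell|^2+\int|w|^{p+1}=0,$$
and all $P_\ell(a)$ are positive. Singular solutions must therefore be sought in a larger class.

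Put $A(z)=P_0(a+z)$. Suppose that $W\not\equiv0$ is a periodic $C^{2m}$ solution of
\begin{equation}\label{ode}
A(\partial_s)W+|W|^{p-1}W=0 .
\end{equation}
Since $ap=a+2m$, the function $u=|x|^{-a}W(-\log|x|)$ solves \eqref{power} away from the origin, and it is unbounded. Since $2a+2m<n$, it belongs to $H^m_{loc}\cap L^{p+1}_{loc}(\R^n)$. Cutting off a test function in $B_\varepsilon$ produces an error $O(\varepsilon^{N-a})$. So $u$ is an energy solution in $\R^n$.

Suppose moreover that $p$ is an odd integer, so that $W$ is smooth. Let $0\in\Omega$, and let $\zeta\in C_0^\infty(\Omega)$ equal $1$ near $0$. Then $U=\zeta u$ solves \eqref{dir} with
$$f:=(-\Delta)^mU+|U|^{p-1}U\in C_0^\infty(\Omega).$$
If $v$ were a bounded solution with the same $f$, we could test both equations with $U-v\in H^m_0\cap L^{p+1}$. Monotonicity of $|y|^{p-1}y$ would give $v=U$, which is absurd.

Thus all our negative statements reduce to finding periodic solutions of \eqref{ode}.

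\begin{proof}[Proof of the second parts of Theorems \ref{thm liouville} and \ref{thm main}]
Let $p\ge p_c$, that is, $\Theta(a)\ge\pi$. Since $a>0$, the function $\theta_a$ tends to $0$ at $0$ and at $\infty$. So $\theta_a(\xi)=\pi$ for some $\xi$, and $A(i\xi)$ is real and negative. Then
$$W(s)=|A(i\xi)|^{\frac1{p-1}}e^{i\xi s}$$
solves \eqref{ode}, with values in $\mathbb C=\R^2\subset\R^d$. If $\Theta(0)>\pi$, then $p_c<\infty$, and this applies to all large odd $p$.
\end{proof}

For real solutions we use the method of harmonic balance, made rigorous by a fixed point argument in the spirit of Bergen and Franks \cite{BF}. Set
$$S(\xi)=\sum_{j=3,5,7,\dots}j\,\frac{|A(i\xi)|}{|A(ij\xi)|}.$$
The quotient $|A(i\xi)|/|A(ij\xi)|$ is the product of the factors
\begin{equation}\label{factor}
\left(\frac{t^2+\xi^2}{t^2+j^2\xi^2}\right)^{1/2}\le1,\qquad t=2k+a\ \mbox{ or }\ t=2k+N-a,\quad0\le k<m.
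\end{equation}
In particular $S$ is decreasing.

\begin{lem}\label{lem balance}
If $S(\xi_1)\le1/4$ and $\theta_a(\xi_1)>\pi+4S(\xi_1)$ for some $\xi_1>0$, then \eqref{ode} has a nontrivial real periodic solution.
\end{lem}

\begin{proof}
Write $S=S(\xi_1)$, and choose $\xi_2>\xi_1$ with $\theta_a(\xi_2)<1$. Averages are taken over $[0,2\pi]$, and $\hat h_j=\fint he^{-ij\tau}$. Let $\mathcal C$ be the closed convex set of real functions $h\in C^1(\R)$ with
$$h(\tau+\pi)=-h(\tau),\qquad\hat h_1=0,\qquad\|h'\|_\infty\le2S,\qquad\|h\|_\infty\le2S/3 .$$
For $h\in\mathcal C$ put $w=\cos\tau+h$, $F=|w|^{p-1}w$ and $M=\fint|F|$. By H\"older's inequality,
$$\fint|w|^{p+1}\ge M\Big(\fint|w|^{p+1}\Big)^{\frac1{p+1}}\ge M\Big(\fint w^2\Big)^{1/2}\ge\frac M{\sqrt2}.$$
Therefore
$$\re\hat F_1=\fint|w|^{p+1}-\fint Fh\ge\Big(\frac1{\sqrt2}-\frac16\Big)M\ge\frac M2 .$$
Since $\fint Fw'=0$, we also have $|\im\hat F_1|=|\fint Fh'|\le2SM$. Hence $\beta:=\arg\hat F_1$ satisfies $|\beta|\le4S\le1$.

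For $\xi\in[\xi_1,\xi_2]$ define
$$\lambda=\frac{|A(i\xi)|}{2|\hat F_1|},\qquad h^*=-\lambda\sum_{j\ \mathrm{odd},\ |j|\ge3}\frac{\hat F_j}{A(ij\xi)}\,e^{ij\tau},$$
and let $\xi^*$ be the point of $[\xi_1,\xi_2]$ nearest to $\xi+\theta_a(\xi)-\pi-\beta$. From $|\hat F_j|\le M\le2|\hat F_1|$ we get
$$\|(h^*)'\|_\infty\le2S(\xi)\le2S,\qquad\|h^*\|_\infty\le2S/3 .$$
So $(h,\xi)\mapsto(h^*,\xi^*)$ is a continuous map of $\mathcal C\times[\xi_1,\xi_2]$ into itself. It is compact, because $|A(ij\xi)|\ge c|j|^{2m}$ bounds $h^*$ in $C^2$. By Schauder's theorem it has a fixed point $(h,\xi)$.

The quantity $\theta_a(\xi)-\pi-\beta$ is positive if $\xi=\xi_1$ and negative if $\xi=\xi_2$. So the fixed point has $\xi_1<\xi<\xi_2$ and $\theta_a(\xi)=\pi+\beta$. This means that $A(i\xi)/2=-\lambda\hat F_1$. Together with $h=h^*$, it gives $A(ij\xi)\hat w_j=-\lambda\hat F_j$ for every integer $j$; the even coefficients vanish on both sides. Thus $A(\xi\partial_\tau)w+\lambda|w|^{p-1}w=0$. It follows that $w\in C^{2m}$ and that $W(s)=\lambda^{\frac1{p-1}}w(\xi s)$ solves \eqref{ode}.
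\end{proof}

\begin{proof}[Proof of Theorem \ref{thm real}]
In the first case $m\ge3$ and $a$ are fixed, and $p>p_S$ for large $n$. Take $\xi_1=\sqrt n$. Keeping only the factors \eqref{factor} with $t=a,a+2,a+4$, we find
$$\limsup_{n\to\infty}S(\xi_1)\le\sum_{j=3,5,\dots}j^{-2}=\frac{\pi^2}8-1<\frac14 .$$
By \eqref{largen}, $\theta_a(\xi_1)\to m\pi/2>\pi+1$. So Lemma \ref{lem balance} applies for large $n$.

In the second case $a\le1/4$ and $N\ge5$. Take $\xi_1=\sqrt m$. At least $k_m=\lfloor\sqrt m/2\rfloor$ of the factors \eqref{factor} have $t\le\xi_1$. Hence
$$S(\xi_1)\le\sum_{j\ge3}j\Big(\frac2{1+j^2}\Big)^{k_m/2}\to0\quad\mbox{as }m\to\infty,$$
uniformly in $a$ and $N$. By \eqref{largem}, Lemma \ref{lem balance} applies for $m\ge m_0$, after enlarging $m_0$ if necessary.
\end{proof}

\section{The Liouville theorem}\label{sec liouville}

Here we prove the first part of Theorem \ref{thm liouville}. Let $a=\frac{2m}{p-1}$, so that $\Theta(a)<\pi$. By translation and scaling it is enough to prove that
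\begin{equation}\label{goal}
\|u\|_{L^\infty(B_1)}\le C(m,n,p,d)\quad\mbox{whenever }\overline{B_4}\subset\Omega .
\end{equation}

By mollification, the equation can be tested with any compactly supported function in $H^m\cap L^{p+1}$. By convexity, $u$ minimizes the energy with respect to such perturbations. Using \eqref{inner}, we obtain
\begin{equation}\label{ids}
D(u;\varphi)+\int\varphi|u|^{p+1}=0,\qquad I(u;X)=\frac1{p+1}\int|u|^{p+1}\dv X
\end{equation}
for all $\varphi$ and $X$ in $C_0^\infty(\Omega)$. The first lemma is a standard local energy estimate, compare \cite{Be}.

\begin{lem}\label{lem energy}
We have $\|u\|_{H^m(B_3)}^2+\int_{B_3}|u|^{p+1}\le C$.
\end{lem}

\begin{proof}
Let $e(r)=\int_{B_r}|\nabla^mu|^2+|u|^{p+1}$ and $3\le r<R\le4$. Take for $\varphi$ in \eqref{ids} a cut-off function between $B_r$ and $B_R$. With norms in $L^2(B_R)$, this gives
$$e(r)\le C\sum_{k<m}(R-r)^{k-m}\|\nabla^mu\|\,\|\nabla^ku\|.$$
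Use the interpolation inequality $\|\nabla^ku\|\le t^{m-k}\|\nabla^mu\|+Ct^{-k}\|u\|$, with $t$ a small multiple of $R-r$. Then Young's inequality yields
$$e(r)\le\tfrac14\|\nabla^mu\|^2+C(R-r)^{-2m}\|u\|^2\le\tfrac12e(R)+C(R-r)^{-2m\frac{p+1}{p-1}}.$$
The usual iteration \cite[Lemma 6.1]{Gi} gives $e(3)\le C$. The lower derivatives are bounded by interpolation.
\end{proof}

\begin{lem}\label{lem morrey}
There is $b\in(0,a)$, depending only on $m,n,p$, such that
$$\int_{B_r(x_0)}|u|^{p+1}\le Cr^{N-2b}\qquad\mbox{for all }x_0\in B_2,\ 0<r\le1/2 .$$
\end{lem}

\begin{proof}
Take $K$ and $\delta$ from Lemma \ref{lem symbol}. Since $a(p+1)=2m+2a$, we can fix $b\in(0,a)$ with $a-b\le\delta$ and
\begin{equation}\label{coef}
1-Ka+K\frac{2m+2b}{p+1}=1-\frac{2K(a-b)}{p+1}\ge\frac12 .
\end{equation}
By continuity of the integral in $x_0$, it suffices to treat points $x_0$ that are good for a localization of $u$. Move such a point to the origin. Let $\zeta\in C_0^\infty(B_1)$ equal $1$ on $B_{1/2}$. Using \eqref{ids} with $\zeta\varphi_b$ and $\zeta X_b$, we get
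\begin{multline*}
(1-Ka)D(u;\zeta\varphi_b)-KI(u;\zeta X_b)\\
+\int|u|^{p+1}\Big[(1-Ka)\zeta\varphi_b+\frac K{p+1}\dv(\zeta X_b)\Big]=0 .
\end{multline*}
On $B_{1/2}$ the integrand of the first line is that of $Q_b(\zeta u)$, and the bracket is at least $\varphi_b/2$ by \eqref{coef}. All integrals over $B_1\setminus B_{1/2}$ are bounded by Lemma \ref{lem energy}. Hence
$$Q_b(\zeta u)+\frac12\int_{B_{1/2}}|u|^{p+1}|x|^{2b-N}\le C .$$
By Proposition \ref{prop}, $Q_b(\zeta u)\ge0$. As $2b<N$, the lemma follows.
\end{proof}

Now set $V=|u|^{p-1}$, so that $(-\Delta)^mu+Vu=0$. H\"older's inequality and Lemmas \ref{lem energy} and \ref{lem morrey} give
$$\int_{B_r(x_0)\cap B_2}V\le Cr^{N+\varepsilon},\qquad\varepsilon=2(a-b)\frac{p-1}{p+1}>0,$$
for all $x_0\in B_2$ and $r>0$. Also $u$ and $Vu$ are bounded in $L^1(B_2)$. Lemma \ref{lem app} in the appendix now gives \eqref{goal}. If $\Omega=\R^n$, we apply the resulting estimate in balls of radius tending to infinity and conclude that $u\equiv0$. Theorem \ref{thm liouville} is proved.

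\section{Regularity for the Dirichlet problem}\label{sec dir}

It remains to prove the first part of Theorem \ref{thm main}. Functions in $H^m_0(\Omega)$ are extended by zero, and $\nu$ denotes the outer normal. Constants do not depend on $g$. We write $\mathcal F=\|f\|_{L^q(\Omega)}$.

Condition \eqref{sign} implies that $t\mapsto G(ty)$ is nondecreasing on $[0,\infty)$; in particular $G\ge0$. So $J$ is coercive on $H_0^m$, and it is weakly lower semicontinuous by Fatou's lemma. Hence it has a minimizer, for which $G(u)\in L^1$.

\begin{lem}\label{lem ineq}
Let $u$ be a minimizer of $J$ or a bounded weak solution of \eqref{dir}. Then
\begin{equation}\label{outer}
D(u;\varphi)\le\int\varphi\,f\cdot u
\end{equation}
for every smooth $\varphi\ge0$, and
\begin{equation}\label{stat}
\int G(u)\dv X\le I(u;X)-\int f\cdot(X\cdot\nabla)u
\end{equation}
for every smooth vector field $X$ with $X\cdot\nu\ge0$ on $\partial\Omega$.
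\end{lem}

\begin{proof}
We may assume that $\varphi$ and $X$ have compact support in $\R^n$. Since $X\cdot\nu\ge0$, the flow of $X$ satisfies $\Phi_{-t}(\Omega)\subset\Omega$ for $t\ge0$. Hence $u\circ\Phi_t\in H^m_0(\Omega)$ for $t\ge0$.

Let $u$ be a minimizer. For small $t>0$ we have $G((1-t\varphi)u)\le G(u)$, and comparison with $(1-t\varphi)u$ gives \eqref{outer}. Comparison with $u\circ\Phi_t$ gives \eqref{stat}, by \eqref{inner} and the identity $\int G(u\circ\Phi_t)=\int G(u)\det D\Phi_{-t}$.

Let $u$ be a bounded weak solution. Testing with $\varphi u$ gives \eqref{outer}. With $h=f-g(u)\in L^2$, the function $u$ minimizes $\int\frac12|\nabla^mv|^2-h\cdot v$ over $v\in H^m_0$. Comparison with $u\circ\Phi_t$ gives $I(u;X)\ge\int h\cdot(X\cdot\nabla)u$. Since $\int g(u)\cdot(X\cdot\nabla)u=-\int G(u)\dv X$, this is \eqref{stat}.
\end{proof}

Let $\psi$ solve $\Delta\psi=1$ in $\Omega$ with $\psi=0$ on $\partial\Omega$, and let $Y$ be a smooth extension of $\nabla\psi$ to $\R^n$. Then $\dv Y=1$ in $\Omega$, and $Y\cdot\nu\ge c>0$ on $\partial\Omega$ by Hopf's lemma. Taking $\varphi=1$ in \eqref{outer}, and then $X=Y$ in \eqref{stat}, we obtain
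\begin{equation}\label{global}
\|u\|_{H^m}^2+\int G(u)\le C\mathcal F^2 .
\end{equation}

\begin{proof}[Proof of the first part of Theorem \ref{thm main}]
Take $K$ and $\delta$ from Lemma \ref{lem symbol} with $a=0$, and let $0<b\le\min(\delta,1)$. Fix a good point of $u$ in $\Omega$ and move it to the origin. The constants below depend neither on this point nor on $b$.

The domain satisfies a uniform exterior ball condition, of radius $r_0$ say. Thus $|x+r_0\nu(x)|\ge r_0$ for $x\in\partial\Omega$, that is, $x\cdot\nu\ge-|x|^2/(2r_0)$. Consequently, for a constant $\Lambda$ depending only on $\Omega$, the field
$$X=X_b+Z,\qquad Z=\Lambda|x|^{2b-N+2}\,Y,$$
satisfies $X\cdot\nu\ge0$ on $\partial\Omega$. This property is preserved when $X$ is multiplied by $\chi(x/\varepsilon)$. Add \eqref{outer} with $\varphi=\varphi_b$ to $K$ times \eqref{stat}. By Proposition \ref{prop},
\begin{equation}\label{key}
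c\|u\|_b^2\le Q_b(u)\le KI(u;Z)-K\int G(u)\dv X+C\int|f|\big(|u|+|x||\nabla u|\big)\varphi_b .
\end{equation}
We estimate the three terms on the right. The estimate of the last one also shows that it is finite, which justifies the limit $\varepsilon\to0$ in the terms containing $f$.

For the first term, apply \eqref{dom} with $\beta=2b+1$ and split the integral at $|x|=r$. By \eqref{global},
$$|I(u;Z)|\le C\sum_{k=1}^m\int|\nabla^ku|^2|x|^{2k+2b+1-n}\le Cr\|u\|_b^2+C_r\mathcal F^2 .$$

For the second term, note that $\dv X\ge(2m-C|x|)\varphi_b$ in $\Omega$. The right-hand side is positive for $|x|<2m/C$ and bounded elsewhere. So $\dv X\ge-C$, and $G\ge0$ together with \eqref{global} gives
$$-\int G(u)\dv X\le C\mathcal F^2 .$$

For the third term, the assumptions $q>\frac n{2m}$ and $q\ge2$ provide $\gamma>0$ such that
$$\int_\Omega|f|^2|x|^{4m-n-2\gamma}\le C\mathcal F^2,$$
by H\"older's inequality. Hardy's inequality gives
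$$\int|u|^2|x|^{2b+2\gamma-n}\le(b+\gamma)^{-2}\int|\nabla u|^2|x|^{2+2b+2\gamma-n}\le C\|u\|_b^2 .$$
By the Cauchy--Schwarz inequality, the third term is therefore at most $C\mathcal F\|u\|_b$.

Choose $r$ small. Since $\|u\|_b$ is finite, \eqref{key} now yields $\|u\|_b\le C\mathcal F$. Letting $b\to0$ and using \eqref{lebesgue}, we find $|u(0)|\le C\mathcal F$. Almost every point is good, so \eqref{apriori} holds.

In particular minimizers are bounded, and hence are weak solutions of \eqref{dir}. For them $(-\Delta)^mu=f-g(u)\in L^q(\Omega)$. The linear $L^q$ theory \cite[Chapter 2]{GGS} gives $u\in W^{2m,q}(\Omega)$, so $u$ is H\"older continuous on $\overline\Omega$. If $f$ and $g$ are H\"older continuous as stated, then so is $f-g(u)$, and the Schauder theory gives $u\in C^{2m}(\overline\Omega)$.
\end{proof}

\appendix
\section{The Morrey estimate used in Section \ref{sec liouville}}

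The following bootstrap is of the same type as those of Pacard \cite{Pa} and of \cite[Appendix]{DDWW}.

\begin{lem}\label{lem app}
Let $V\ge0$ and $u,Vu\in L^1(B_2)$, and suppose that $(-\Delta)^mu+Vu=0$ in $B_2$ in the sense of distributions. Assume that for some $\varepsilon,C_1>0$,
$$\int_{B_r(x)\cap B_2}V\le C_1r^{N+\varepsilon}\qquad\mbox{for all }x\in B_2,\ r>0 .$$
Then $\|u\|_{L^\infty(B_1)}\le C\big(\|u\|_{L^1(B_2)}+\|Vu\|_{L^1(B_2)}\big)$, where $C=C(m,n,d,\varepsilon,C_1)$.
\end{lem}

\begin{proof}
We may assume $\|u\|_{L^1}+\|Vu\|_{L^1}\le1$. Let $\mu=V\,dx$ on $B_2$, and let $\Gamma=c_{m,n}|x|^{-N}$ be the fundamental solution of $(-\Delta)^m$. Choose an integer $k\ge2$ with $\kappa:=\frac k{k-1}<1+\frac\varepsilon N$. Summing over dyadic annuli gives
$$\sup_{x\in B_2}\int\Gamma(x-y)^\kappa\,d\mu(y)\le C .$$
Let $T\phi(x)=\int\Gamma(x-y)\phi(y)\,d\mu(y)$, and put $1/t_i=1-i/k$. By Young's inequality for integral operators, $T$ maps $L^{t_i}(\mu)$ to $L^{t_{i+1}}(\mu)$ for $0\le i\le k-2$. By H\"older's inequality, it maps $L^{t_{k-1}}(\mu)=L^k(\mu)$ to functions bounded everywhere on $B_2$.

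Let $r_i=2-i/k$. In $B_{r_i}$ write
$$u=-T(u\mathbf 1_{B_{r_i}})+h_i .$$
Then $(-\Delta)^mh_i=0$ in $B_{r_i}$ and $\|h_i\|_{L^1(B_{r_i})}\le C$. By interior estimates, $|h_i|\le C$ in $B_{r_{i+1}}$. Starting from $\|u\|_{L^1(\mu)}\le1$, we obtain by induction $\|u\|_{L^{t_i}(B_{r_i},\mu)}\le C$ for $i\le k-1$. One more step gives $|u|\le C$ a.e. in $B_{r_k}=B_1$.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BF}
A. R. Bergen and R. L. Franks, Justification of the describing function method, {\em SIAM J. Control} 9 (1971), 568--589.

\bibitem{Be}
F. Bernis, Elliptic and parabolic semilinear problems without conditions at infinity, {\em Arch. Rational Mech. Anal.} 106 (1989), 217--241.

\bibitem{Bl}
S. Blatt, Monotonicity formulas for extrinsic triharmonic maps and the triharmonic Lane--Emden equation, {\em J. Differential Equations} 262 (2017), 5691--5734.

\bibitem{BB}
H. Brezis and F. E. Browder, Strongly nonlinear elliptic boundary value problems, {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 5 (1978), 587--603.

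\bibitem{CWY}
S.-Y. A. Chang, L. Wang and P. C. Yang, A regularity theory of biharmonic maps, {\em Comm. Pure Appl. Math.} 52 (1999), 1113--1137.

\bibitem{DDWW}
J. D\'avila, L. Dupaigne, K. Wang and J. Wei, A monotonicity formula and a Liouville-type theorem for a fourth order supercritical problem, {\em Adv. Math.} 258 (2014), 240--285.

\bibitem{GGS}
F. Gazzola, H.-Ch. Grunau and G. Sweers, {\em Polyharmonic boundary value problems}, Lecture Notes in Mathematics 1991, Springer, Berlin, 2010.

\bibitem{Gi}
E. Giusti, {\em Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{GS}
H.-Ch. Grunau and G. Sweers, Classical solutions for some higher order semilinear elliptic equations under weak growth conditions, {\em Nonlinear Anal.} 28 (1997), 799--807.

\bibitem{Li}
H. Li, Counterexamples for polyharmonic Dirichlet problems and $m$-harmonic capacity, arXiv:2611.39554 (2026).

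\bibitem{Lu}
S. Luckhaus, Existence and regularity of weak solutions to the Dirichlet problem for semilinear elliptic systems of higher order, {\em J. Reine Angew. Math.} 306 (1979), 192--207.

\bibitem{LWZ1}
S. Luo, J. Wei and W. Zou, On the triharmonic Lane--Emden equation, preprint (2016).

\bibitem{LWZ2}
S. Luo, J. Wei and W. Zou, Monotonicity formula and classification of stable solutions to polyharmonic Lane--Emden equations, {\em Int. Math. Res. Not.} (2022).

\bibitem{Ma}
V. Maz'ya, The Wiener test for higher order elliptic equations, {\em Proceedings of the International Congress of Mathematicians} (Beijing, 2002); arXiv:math/0304395.

\bibitem{Pa}
F. Pacard, A note on the regularity of weak solutions of $-\Delta u=u^\alpha$ in $\R^n$, $n\ge3$, {\em Houston J. Math.} 18 (1992), 621--632.

\bibitem{Po}
V. M. Popov, Absolute stability of nonlinear systems of automatic control, {\em Automat. Remote Control} 22 (1961), 857--875.

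\bibitem{To}
F. Tomi, \"Uber elliptische Differentialgleichungen 4. Ordnung mit einer starken Nichtlinearit\"at, {\em Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1976), 33--42.

\bibitem{vW}
W. von Wahl, Existenzs\"atze f\"ur nichtlineare elliptische Systeme, {\em Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II} (1978), 53--62.

\end{thebibliography}
\end{document}
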